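\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\AAA}{\mathscr{A}}
\newcommand{\BBB}{\mathscr{B}}
\newcommand{\CCC}{\mathscr{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gw}[1]{\langle #1\rangle}
\newcommand{\type}[2]{$\mathrm{#1}_{#2}$}
\renewcommand\labelenumi{\rm (\roman{enumi})}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
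\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{setup}[subsection]{Setup}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{example}[subsection]{Example}

\title{Which double Veronese cones are rational?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for the rationality of a del Pezzo threefold of degree one with arbitrary terminal Gorenstein singularities. The main step is to show that a $\QQ$-factorial such threefold is not rational if each of its singular points is of type \type{cA}{1}, \type{cA}{2}, or \type{cD}{4} with irreducible cubic term. Any other singular point produces an explicit conic bundle. We also find the exact list of singularity types that force rationality.
\end{abstract}
\maketitle

\section{Introduction}

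By a \emph{double Veronese cone} we mean a complex sextic hypersurface $X\subset\PP(1^3,2,3)$ that avoids the two orbifold points and has terminal singularities. These are exactly the del Pezzo threefolds of degree one. The smooth ones are not rational by a theorem of Grinenko \cite{Gr}. In the singular case Prokhorov \cite[Theorem~7.1]{P26} proved that a point of type \type{cD}{n} with $n\ge6$, \type{cE}{7} or \type{cE}{8} makes $X$ rational. He also showed that a point of any type other than \type{cA}{1}, \type{cA}{2}, \type{cD}{4} gives a birational conic bundle structure. We strengthen these sufficient conditions and complete them to a criterion.

\subsubsection*{Non-rationality.}
Call a terminal Gorenstein singular point \emph{mild} if it is of type \type{cA}{1} or \type{cA}{2}, or if it is a \type{cD}{4} point $u^2+f(x,y,w)=0$ such that the cubic term of $f$ is irreducible.

\begin{theorem}\label{thm:main}
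A $\QQ$-factorial double Veronese cone all of whose singular points are mild is not rational.
\end{theorem}

No assumption is made on the number of singular points, their position, or their Milnor numbers. The condition on the cubic term cannot be dropped (Example~\ref{ex:D4}).

\subsubsection*{The criterion.}
If $X$ has a singular point that is not mild, then in suitable coordinates its equation is
\begin{equation}\label{eq:conic}
z^2=x_3^2P_4(x_1,x_2,y)+x_3P_5(x_1,x_2,y)+P_6(x_1,x_2,y)
\end{equation}
(Proposition~\ref{prop:conic}). So $X$ is birational to a conic bundle over $\PP(1,1,2)$.

\begin{theorem}\label{thm:criterion}
Let $X$ be a double Veronese cone.
\begin{enumerate}
\item Suppose that $X$ is $\QQ$-factorial. Then $X$ is rational if and only if it has a singular point that is not mild, and a standard model $V\to S$ of the conic bundle \eqref{eq:conic} has the following two properties: its discriminant $\Delta$ satisfies $|2K_S+\Delta|=\varnothing$, and its intermediate Jacobian is a product of Jacobians of curves.
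\item Suppose that $X$ is not $\QQ$-factorial. Then $X$ is non-rational if and only if it is obtained by blowing up either one point on a $\QQ$-factorial quartic double solid with at worst \type{cA}{1} singularities, or two points on a smooth cubic threefold.
\end{enumerate}
\end{theorem}

In (ii), blowing up a point means blowing up a smooth point of a $\QQ$-factorialization and passing to the anticanonical model.

\subsubsection*{Singularities that force rationality.}
The optimal form of \cite[Theorem~7.1(ii)]{P26} is as follows.

\begin{theorem}\label{thm:types}
A double Veronese cone is rational if it has a singular point of a type other than \type{cA}{1}, \type{cA}{2}, \type{cA}{3}, \type{cD}{4}, \type{cD}{5}, \type{cE}{6}. Each of these six types occurs on a non-rational double Veronese cone.
\end{theorem}

\subsubsection*{Method and related work.}
We use the obstruction from quantum cohomology due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rests on Iritani's blowup formula \cite{Ir}. In the form given by Cai \cite{Cai}, it says that multiplication by the Euler field of a rational threefold has no eigenvalue of multiplicity greater than two on even cohomology. Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} found such an eigenvalue for conic bundles. In this way they proved Shokurov's conjecture \cite{Sh} and finished the classification of rational nodal quartic double solids begun in \cite{CPS}. The two results that we take from these preprints are stated in Section~\ref{sec:prelim}.

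The varieties of Theorem~\ref{thm:main} come with no evident conic bundle structure, and we do not decide whether they can have one. We work directly with a resolution of $X$. A small change of its almost complex structure separates the infinitely near singular points. The associativity equations then determine the quantum product to low order. Finally, the difference of two eigenvalues in a certain cluster satisfies a differential equation, which forces a pole that the geometry does not allow. The equations of Section~\ref{sec:wdvv} are analogous to those of Hu \cite{Hu} for smooth complete intersections, with exceptional classes in place of primitive cohomology.

Section~\ref{sec:mild} constructs the resolution, and Sections~\ref{sec:gw} and~\ref{sec:wdvv} study its Gromov--Witten invariants. The multiple eigenvalue is found in Section~\ref{sec:eigen}. The three theorems are deduced in Section~\ref{sec:rat}. The appendix computes the invariants of contracted curves.

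\section{Preliminaries}\label{sec:prelim}

We work over $\CC$. A \emph{del Pezzo threefold} is a projective threefold $X$ with terminal Gorenstein singularities and $-K_X=2A$ for an ample Cartier divisor $A$. Its degree is $A^3$, and those of degree $2$ are the quartic double solids. In degrees $1$ and $2$ we have $\Pic(X)=\ZZ A$, and $|2A|$ has no base points. A curve $C$ with $A\cdot C=1$ is smooth and rational, unless $A^3=1$ and $C$ is a fiber of the projection $X\dashrightarrow\PP^2$ \cite[\S4]{P26}. Such a fiber is a Weierstrass cubic cut out by two members of $|A|$.

For a smooth projective threefold $W$ we consider the big quantum product $*$ on $H^{\mathrm{ev}}(W)$. Its coefficients are formal series in the Novikov variables and in the coordinates $\tau$ on $H^0\oplus H^4\oplus H^6$. Let $U$ be the multiplication by the Euler field. At $\tau=0$ it is the multiplication by $c_1(W)$.

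\begin{theorem}[{\cite{KKPY}, \cite[Theorem~5.6]{Cai}; see \cite[\S2]{CKPZ}}]\label{thm:atoms}
If $W$ is rational, then every eigenvalue of $U$, over the algebraic closure of the fraction field of the coefficient ring, has algebraic multiplicity at most $2$.
\end{theorem}

\begin{theorem}[{\cite[\S1]{CKPZ}}]\label{thm:shokurov}
A standard conic bundle $V\to S$ over a rational surface, with discriminant $\Delta$, is rational if and only if $|2K_S+\Delta|=\varnothing$ and the principally polarized intermediate Jacobian of $V$ is a product of Jacobians of curves.
\end{theorem}

Theorem~\ref{thm:shokurov} is not used in the proof of Theorem~\ref{thm:main}.

Each class $\gamma$ defines a derivation $\partial_\gamma$ of the coefficient ring; divisor classes act on the Novikov variables. The dimension axiom gives $\partial_\gamma U=\gamma*{}+[\gamma*{},\mathrm{Gr}]$, where $\mathrm{Gr}$ is the grading operator. Let $\BBB$ be a direct factor of the quantum algebra over a differential extension of the coefficient ring. Then
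\begin{equation}\label{eq:trace}
\partial_\gamma\tr_\BBB(U^k)=k\tr_\BBB(U^{k-1}\gamma*{}).
\end{equation}
Indeed, the commutator does not contribute to the trace, and neither does the derivative of the projector onto $\BBB$, which is block off-diagonal.

Algebraic and symplectic Gromov--Witten invariants agree \cite{LT}. So we may compute them with any almost complex structure tamed by a K\"ahler form.

\section{Mild singularities}\label{sec:mild}

Let $P\in V$ be an isolated double point given by $F=F_2+F_3+\dots=0$ in $\CC^4$. It is mild in exactly the following three cases:
\begin{itemize}
\item $\rk F_2\ge3$;
\item $\rk F_2=2$ and $F_3|_{\ker F_2}\ne0$;
\item $\rk F_2=1$ and $F_3|_{\ker F_2}$ is irreducible.
\end{itemize}
We say that $P$ has \emph{type} I in the first case and \emph{type} II in the other two. We call $P$ \emph{ordinary} if it is isomorphic to $uv+x^2+y^2=0$ or to $uv+x^3+y^3=0$.

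\begin{construction}\label{con:blowup}
The \emph{elementary blowup} $V'\to V$ of a point of type I is its usual blowup. The exceptional divisor $G$ is an irreducible quadric, and $K_{V'/V}=G$.

For type II write $F_2=uv$, where the linear forms $u$ and $v$ may coincide. Blow up the origin of $\CC^4$, and then the plane $u=0$ in the exceptional $\PP^3$. Let $V'$ be the proper transform of $V$; thus $V'$ is obtained from $V$ by blowing up a point and a plane. The two ambient exceptional divisors correspond to the weights $(2,1,1,1)$ and $(1,1,1,1)$, with $u$ listed first, and $F$ has orders $3$ and $2$ along them. They cut out Cartier divisors $G_1$, $G_2$ on $V'$ such that
\begin{equation}\label{eq:ideals}
K_{V'/V}=G_1+G_2,\qquad \mm_P\OOO_{V'}=\OOO(-G_1-G_2),\qquad (u,\mm_P^2)\OOO_{V'}=\OOO(-2G_1-G_2).
\end{equation}
The divisor $G_2$ is the reduced plane $v=0$, so $V'$ is smooth along it. The rest of the exceptional locus is irreducible. It is covered by the three smooth charts of the weighted blowup.
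\end{construction}

\begin{lemma}\label{lem:deform}
Let $P\in V$ be mild.
\begin{enumerate}
\item The singular points of $V'$ over $P$ are mild.
\item There is a deformation $V_t$ of the germ $V$ whose proper transforms $V'_t$, under the same ambient blowups, form a locally trivial deformation of $V'$, and which has the following property for small $t\ne0$. The origin of $V_t$ is ordinary if $P$ is a \type{cA}{} point, and is a \type{cA}{2} point if $P$ is a \type{cD}{4} point.
\end{enumerate}
\end{lemma}

\begin{proof}
For a \type{cA}{} point, the Morse lemma and Weierstrass preparation give
\[
F=uv+y^2+x^2\beta(x)\qquad\text{or}\qquad F=uv+y^3+x^2\alpha(x)y+x^3\beta(x).
\]
The singular points of $V'$ lie in the $x$-chart, where the equation is $uv+y^2+\beta(x)$ or $uv+y^3+\alpha(x)y+\beta(x)$. They are mild. To obtain $V_t$, replace $\alpha(x),\beta(x)$ by $\alpha(x+t),\beta(x+t)$. This changes the chart by a translation. Since $P$ is isolated, $\beta$ (respectively $4\alpha^3+27\beta^2$) is not identically zero. Hence the origin becomes ordinary.

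Now let $F=u^2+f(x,y,w)$. If the cubic $f_3=0$ is smooth, then $V'$ is smooth and we take $F+tuy$. Otherwise we may assume that its node or cusp is $(1:0:0)$. The singular points of $V'$ lie on the line $x=y=w=0$ in the chart
\[
xu^2+g(x,y,w)=0,\qquad g=x^{-3}f(x,xy,xw),
\]
and they satisfy $u^2+g_x(0)=0$. Write $g(0,y,w)=g_2+g_3$, and choose coordinates so that $g_2$ contains $y^2$.

At a singular point with $u\ne0$ the quadratic part has rank at least $3$. At a singular point with $u=0$, restrict the cubic part to the kernel of the quadratic part. The result is $xu^2+h$, with $h$ independent of $u$. A nonzero vector of the kernel with $x=u=0$ is tangent to the cusp, so $h$ does not vanish on it. Hence $xu^2+h$ is nonzero if the kernel has dimension $2$, and irreducible if the kernel has dimension $3$. This proves (i).

The Milnor algebra of $g_2+g_3$ is spanned by $1,w$. By Nakayama's lemma, the Tjurina algebra of the multigerm $(V',\Sing V')$ is generated over $\CC\{x\}$ by $1,w,u,uw$. The products of these generators with $x^j$ are the transforms of
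\[
x^{j+3},\qquad x^{j+2}w,\qquad x^{j+1}u,\qquad x^juw.
\]
So finitely many such monomials $m_k$ induce a versal deformation of the multigerm. By the implicit function theorem there are functions $\lambda_k(t)$, vanishing at $0$, such that $F+tuy+\sum\lambda_k(t)m_k$ induces the trivial deformation. For $t\ne0$ its quadratic part has rank $2$, and its cubic part remains irreducible modulo $u$. So the origin is a \type{cA}{2} point.
\end{proof}

Applying (ii) once or twice, we deform $P$ to an ordinary point together with copies of all singular points of $V'$. By semicontinuity, an elementary blowup therefore decreases the total Milnor number. Thus finitely many elementary blowups resolve $P$.

\begin{setup}\label{setup}
Until the end of Section~\ref{sec:eigen}, $X$ is a singular $\QQ$-factorial del Pezzo threefold of one of two kinds, and $a,b$ are the following numbers:
\begin{itemize}
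\item $A^3=1$, the singular points are mild, and $(a,b)=(60,312)$;
\item $A^3=2$, the singular points are of type \type{cA}{1}, and $(a,b)=(12,40)$.
\end{itemize}
Let $\pi\colon W\to X$ be a resolution by elementary blowups. In the second case they all have type I. Let $E_1,\dots,E_r$ be the total transforms of all the divisors $G$, $G_1$, $G_2$, and put $E=\sum E_i$. Then $c_1(W)=2A-E$. Since $X$ is $\QQ$-factorial, $A,E_1,\dots,E_r$ is a basis of $H^2(W,\QQ)$.

The indices that come from one blowup form a \emph{block}, of type I or II. When we discuss a single block we number its indices $1$, or $1,2$.
\end{setup}

\begin{proposition}\label{prop:J}
There are an almost complex structure $J$ on $W$, tamed by a K\"ahler form, and a compact set $Z$ in a small neighborhood of the exceptional locus, with the following properties.
\begin{enumerate}
\item Near $Z$ the structure $J$ is integrable, and $Z$ is the exceptional locus of the elementary blowups of ordinary points, one for each block. The irreducible components of $Z$ have classes $E_i$.
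\item The class $A$ is represented by a closed form that tames $J$ on $W\setminus Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $X$ in a projective space. We modify $J$ together with a smooth map $\pi'$ from $W$ to this space, homotopic to $\pi$, and we keep two conditions. First, near a compact set $Z$ the structure $J$ is integrable, and $\pi'$ is a holomorphic resolution of finitely many mild germs by elementary blowups, with total transforms of classes $E_i$. Second, the pull-back of the Fubini--Study form tames $J$ outside $Z$. Both conditions hold at the start.

If one of the germs is not ordinary, apply Lemma~\ref{lem:deform}(ii) to it. By local triviality the remaining blowups extend over the family. We get a smooth family of complex manifolds with holomorphic maps to the projective space. Trivialize it smoothly near the exceptional locus. In a compact collar disjoint from this locus, interpolate between the new and the old pairs $(J,\pi')$. Taming is an open condition, so both conditions persist for small $t$. After finitely many steps all the germs are ordinary.
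\end{proof}

The components of $Z$ are described in the appendix. Every irreducible curve $C\subset Z$ has $c_1\cdot C\ge1$, except for three disjoint \emph{flopping curves} in each block of type II, which have $c_1\cdot C=0$.

\section{Gromov--Witten invariants}\label{sec:gw}

\begin{notation}
Put $l=A^2\in H^4(W)$, and let $p\in H^6(W)$ be the cube of $A$. Define $e_i\in H^4(W,\QQ)$ by $A\cdot e_i=0$ and $E_j\cdot e_i=\delta_{ij}$. Let $K=\CC(q_1,\dots,q_r)$, and let $L$ be the $K$-span of all $E_i$ and $e_i$. We normalize the pairing and the genus zero invariants as follows:
\[
(x,y)=\frac1{A^3}\int_W xy,\qquad
\gw{\gamma_1,\dots,\gamma_m}_d=\frac1{A^3}\sum_{A\cdot\beta=d}\gw{\gamma_1,\dots,\gamma_m}^W_\beta\prod_iq_i^{E_i\cdot\beta}.
\]
The last expression is homogeneous in $q$ of degree $2d-\sum(\operatorname{codim}\gamma_k-1)$. The Novikov variable of $A$ is $Q$. We put
\[
D=Q\,\partial/\partial Q,\qquad \partial_i=q_i\,\partial/\partial q_i,\qquad \partial=\textstyle\sum\partial_i.
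\]
Until the last step of Section~\ref{sec:eigen} we use the small quantum product, that is, $\tau=0$.
\end{notation}

\subsection{Contracted curves}\label{ss:local}
By Proposition~\ref{prop:J}(ii), a $J$-holomorphic curve with $A\cdot\beta=0$ lies in $Z$. So at $Q=0$ the classes $A,l,p$ act by the cup product, and
\[
E_i*x=c_ix+(E_i,x)p\qquad(x\in L).
\]
Here the $c_i$ are commuting self-adjoint operators on $L$, and $c_i$ vanishes on the blocks that do not contain $i$. (From now on the first Chern class is always written $c_1(W)$.) By the divisor axiom, within a block
\begin{equation}\label{eq:ci}
c_iE_j=\sum_k(Y_{ijk}e_k+\partial_i\partial_jR_k\,E_k),\qquad
c_ie_j=\sum_k(\partial_i\partial_kR_j\,e_k+\partial_i\Omega_{jk}\,E_k).
\end{equation}
The symmetric tensors $Y$, $R$, $\Omega$ are the unnormalized generating functions of $\gw{E_i,E_j,E_k}^W_\beta$, $\gw{e_k}^W_\beta$, $\gw{e_j,e_k}^W_\beta$ for $A\cdot\beta=0$. They are computed in the appendix. For type I,
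\begin{equation}\label{eq:dataI}
Y_{111}=2,\qquad R_1=2/q_1,\qquad \Omega_{11}=-1/q_1^2.
\end{equation}
For type II they are symmetric under the exchange $1\leftrightarrow2$, and with $\zeta=q_2/q_1$ we have
\begin{equation}\label{eq:dataII}
\begin{gathered}
(Y_{111},Y_{112},Y_{122},Y_{222})=\frac{(1-4\zeta,\ 1+2\zeta,\ -2-\zeta,\ 4-\zeta)}{1-\zeta},\\
R_1=\frac{3-\zeta}{q_1},\qquad \Omega_{11}=-\frac{3-3\zeta+\zeta^2}{q_1^2},\qquad \Omega_{12}=-\frac1{q_1q_2}.
\end{gathered}
\end{equation}
Put $c=\sum c_i$. The matrix $C_{jk}=\sum_iY_{ijk}$ is $(2)$ or $\left(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\right)$. In particular, the entries of $c$ are Laurent polynomials.

Define $\nabla q_1=A^3\cdot(q_1e_1-E_1)$ for type I, and
\[
\nabla q_1=q_1e_1-(2-\zeta)E_1-E_2,\qquad \nabla q_2=q_2e_2-E_1-(2-\zeta^{-1})E_2
\]
for type II. Substitution in \eqref{eq:ci} shows that every $c_i$ kills these vectors. Let $N\subset L$ be their span. For a function $f(q)$ put $\nabla f=\sum(\partial f/\partial q_i)\nabla q_i$. This is the unique vector of $N$ with $(\nabla f,E_i)=\partial_if$ for all $i$.

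For the $j$th block put $s_j=-q_1/A^3$ in type I, and $s_j=-(q_1+q_2)/2$, $t_j=q_1-q_2$ in type II. Then
\begin{equation}\label{eq:metric}
(\nabla s_j,\nabla s_j)=2s_j,\qquad(\nabla s_j,\nabla t_j)=3t_j,\qquad(\nabla t_j,\nabla t_j)=0.
\end{equation}
Hence $L=N\oplus M$ with $M=N^\perp$, and $c_iL\subset M$. Also $L$ is spanned by $M$ and the $E_i$. On a block of $M\simeq L/N$ one computes
\begin{equation}\label{eq:det}
c=4/q_1\quad\text{(type I)},\qquad \det c\,\big|_{q_2=-q_1}=-108/q_1^2\quad\text{(type II)}.
\end{equation}
So $c$ is invertible on $M$.

Identify the vector field $\partial_i$ with the projection of $E_i$ to $N$. The pairing becomes a metric on the $q$-space, and $\nabla f$ is the gradient. By \eqref{eq:metric} this metric is flat, with flat coordinates $\sqrt{2s_j}$ for type I and $t_j^{1/3}$, $s_jt_j^{-1/3}$ for type II. Choose orthonormal flat coordinates $\xi_1,\dots,\xi_r$ block by block, as linear combinations of these. Then $t_j$ is a cubic form in $\xi$, and
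\[
s:=\sum s_j=\tfrac12\sum\xi_\mu^2,\qquad
\Theta:=\nabla s=\sum\xi_\mu\frac{\partial}{\partial\xi_\mu}=\sum2s_j\frac\partial{\partial s_j}+\sum3t_j\frac{\partial}{\partial t_j}.
\]
Greek subscripts on functions denote derivatives with respect to $\xi$.

Differentiation followed by projection to $N$ is the Levi-Civita connection. Indeed, it preserves the metric, so it suffices to check that the Hessian of any $f$ is symmetric. Let $m\in M$ satisfy $cm\equiv E$ modulo $N$. Since $c_jE=cE_j$, the $M$-component of $E_j$ is $c_jm$. So the Hessian is
\[
(\partial_i\nabla f,E_j-c_jm)=\partial_i\partial_jf+((\partial_ic_j)\nabla f,m),
\]
which is symmetric because $\partial_ic_j=\partial_jc_i$.

\begin{lemma}\label{lem:positive}
Let $A\cdot\beta>0$. Suppose that an invariant of class $\beta$ is nonzero, and that its insertions are divisors and at most two of the classes $l,p,e_i$.
\begin{enumerate}
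\item If no $e_i$ is inserted, then $E_j\cdot\beta\ge0$ for all $j$.
\item We have $E_j\cdot\beta\ge0$ for all $j$ of type \textup{I}, with one possible exception: if two classes $e_i$ of type \textup{I} are inserted, then one of these numbers may equal $-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove the divisor insertions. Represent multiples of the others by disjoint cycles that avoid the flopping curves. We choose the cycles for $l$ and $p$ away from $Z$, and the cycle for $e_i$ near the connected component of $Z$ that belongs to its block. Give $p$ weight $2$, and give $l$ and $e_i$ weight $1$. The total weight is $c_1(W)\cdot\beta$.

A $J$-holomorphic curve not contained in $Z$ leaves a fixed small neighborhood of $Z$. Perturb $J$ generically outside that neighborhood. By transversality for simple curves \cite[Ch.~3]{MS}, \cite{CM}, the simple spheres $\Gamma\not\subset Z$ form manifolds of real dimension $2c_1(W)\cdot\Gamma$, and the incidence conditions are transverse. So $c_1(W)\cdot\Gamma$ is at least the total weight of the cycles that $\Gamma$ meets. The inequality is strict if $\Gamma$ meets a flopping curve.

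Since the invariant is nonzero, some stable map of class $\beta$ meets all the cycles. In case (i) its components outside $Z$ use up all of $c_1(W)\cdot\beta$, and none of them meets a flopping curve. By connectedness it has no nonconstant components in $Z$. Positivity of intersections gives (i).

In general, let $n$ be the total anticanonical degree of the components in the divisors of type I. Then $n$ is at most the number of inserted classes $e_i$. If $n=2$, the other components have anticanonical degree $0$ and miss the cycles, so both insertions have type I. Now suppose that the components in a divisor $E_j$ of type I have degree $n_j>0$. They contribute $-n_j$ to $E_j\cdot\beta$, and by connectedness the other components contribute at least $1$. This gives (ii).
\end{proof}

\begin{lemma}\label{lem:laurent}
For $d>0$ and cohomology classes $x,y$, the function $\gw{x,y}_d$ is a Laurent polynomial.
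\end{lemma}

\begin{proof}
If no $e_i$ is inserted, it is a polynomial by Lemma~\ref{lem:positive}(i) and homogeneity. For the other cases use induction on $d$, and take the coefficient of $Q^d$ in
\[
(E*E_j,A*y)=(A*E_j,E*y).
\]
It expresses $\sum_kC_{jk}\gw{e_k,y}_d$ through derivatives of the functions $\gw{A,y'}_d$ and of invariants of lower degree, with Laurent polynomial coefficients. The matrix $C$ is constant and invertible. For $y=A$ only $y'=A,l$ occur, so $\gw{A,e_k}_d$ is a Laurent polynomial. The claim for arbitrary $y$ follows.
\end{proof}

\begin{lemma}\label{lem:lines}
We have $\gw p_1=a$, $\gw{l,l}_1=b$, and $\gw{p,y}_1=0$ for $y\in L$ and for $y=l,p$.
\end{lemma}

\begin{proof}
Here we use the original complex structure. The rational curves of degree one through a point $P\in\Sing X$ do not cover $X$. Indeed, their proper transforms have anticanonical degree at most $1$, so they are not free. By bend-and-break, only finitely many of them pass through a given point other than $P$. So they form a family of dimension at most one. None of them passes through a general point, or meets two general curves cut out by members of $|2A|$.

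Hence the stable maps of degree one that satisfy either incidence condition avoid the exceptional locus, and they have $E_i\cdot\beta=0$ for all $i$. The divisor and dimension axioms now give the vanishing. Since these maps stay in the smooth locus of $X$, their virtual number is unchanged by a smoothing of the hypersurface $X$.

For smooth $X$, the part of the quantum differential operator linear in $Q$ is
\[
-Q\big((2\gw p_1+\gw{l,l}_1)(D^2+D)+\gw p_1\big).
\]
In degrees $1$ and $2$ this operator is $D^4-12Q(6D+1)(6D+5)$ and $D^4-4Q(4D+1)(4D+3)$, by the formulas for the quantum periods in \cite{CCGK}. This gives the values of $a$ and $b$.
\end{proof}

\section{The associativity equations}\label{sec:wdvv}

Define an operator $B$ on $L$ and vectors $v_A,v_l,v_p\in L$ by
\[
(Bx,y)=\gw{x,y}_1,\quad(v_A,x)=\gw x_1,\quad(v_l,x)=\gw{l,x}_1,\quad(v_p,x)=\gw{p,x}_2.
\]
Let $n=\gw{\,}_1$ be the function with no insertions. By Lemma~\ref{lem:positive}, both $n$ and
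\[
\Psi:=2\gw p_2-an
\]
are quadratic forms in $q$. For $x\in L$, Lemma~\ref{lem:lines} gives
\begin{align}
A*A&=l+Q(a+\gw l_1A+nl+v_A)+O(Q^2),\label{eq:AA}\\
A*l&=p+Q(bA+\gw l_1l+v_l)+2Q^2\gw{l,p}_2+\cdots,\label{eq:Al}\\
A*p&=aQl+2Q^2\gw{p,p}_2+\cdots,\label{eq:Ap}\\
A*x&=Q\big((v_l,x)A+(v_A,x)l+Bx\big)+2Q^2(v_p,x)+\cdots,\label{eq:Ax}\\
E_i*x&=c_ix+(E_i,x)p+Q\big((\partial_iv_l,x)A+(BE_i,x)l+(\partial_iB)x\big)\label{eq:Ex}\\
&\qquad+Q^2(\partial_iv_p,x)+\cdots.\notag
\end{align}
The dots stand for $Q^2$ times classes of positive degree, and for multiples of $Q^3$. Moreover, $E_i*l=Q\,\partial_i(\gw l_1l+v_l)+O(Q^2)$ and $E_i*p=O(Q^2)$.

Denote by $[x,y]_d$ the coefficient of $Q^d$ in the identity $(A*x,E_i*y)=(A*y,E_i*x)$. As $x,y$ run over $L$, we obtain
\begin{align*}
[x,y]_1&:\quad Bc_i=c_iB,&
[l,x]_1&:\quad c_iv_l=0,\\
[A,x]_1&:\quad \partial_iv_l+aE_i+c_iv_A=0,&
[A,p]_2&:\quad \partial_i\gw{l,p}_2=a\,\partial_i\gw l_1,\\
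[p,x]_2&:\quad a\,\partial_iv_l+2\gw{p,p}_2E_i+2c_iv_p=0.
\end{align*}
Thus $B$ preserves $N$ and $M$, and $v_l=\nabla\gw l_1$. By $[A,x]_1$, the Hessian of $\gw l_1$ is $-a$ times the metric. Subtracting $a[A,x]_1$ from $[p,x]_2$ gives
\[
(2\gw{p,p}_2-a^2)E_i+c_i(2v_p-av_A)=0,
\]
and both summands vanish because $E_i\notin M$. Since $\gw l_1$ and $\gw{l,p}_2$ are linear forms in $q$, we conclude that
\begin{equation}\label{eq:first}
\begin{gathered}
\gw l_1=-as,\qquad v_l=-a\Theta,\qquad\gw{l,p}_2=-a^2s,\\
2\gw{p,p}_2=a^2,\qquad 2v_p-av_A=\nabla\Psi.
\end{gathered}
\end{equation}

Let $B_{\mu\nu}$ be the matrix of $B|_N$ in the frame $\nabla\xi_\mu$, and put $\Pi_{\mu\nu}=(\partial v_p/\partial\xi_\mu,\nabla\xi_\nu)$. For $x\in N$ the identity $[l,x]_2$ reads
\begin{equation}\label{eq:Pi}
\Pi_{\mu\nu}=a^2(s\delta_{\mu\nu}+\xi_\mu\xi_\nu)-(a+b)B_{\mu\nu}+a\sum_\rho\xi_\rho\frac{\partial B_{\nu\rho}}{\partial\xi_\mu}.
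\end{equation}

\begin{lemma}\label{lem:Phi}
We have $B_{\mu\nu}=\Phi_{\mu\nu}$ for a quadratic form $\Phi$ in $q$, and
\begin{equation}\label{eq:Psi}
\Psi=a^2s^2+(2a\Theta-7a-2b)\Phi.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:first}, $\Psi_{\mu\nu}=2\Pi_{\mu\nu}-aB_{\mu\nu}$. Let $\eta$ be the $1$-form with components $\eta_\nu=\sum_\rho\xi_\rho B_{\nu\rho}$. Then \eqref{eq:Pi} becomes
\[
(\Psi-a^2s^2)_{\mu\nu}=2a\,\partial\eta_\nu/\partial\xi_\mu-(5a+2b)B_{\mu\nu}.
\]
So $\eta$ is closed. It equals $\sum\gw{E_i,\Theta}_1\,dq_i/q_i$, which is rational and homogeneous of degree $2$ in $q$. Hence $\eta=df$ with $f\in K$ of degree $2$. Therefore $B|_N$ is the Hessian of
\[
\Phi=(2af-\Psi+a^2s^2)/(5a+2b).
\]
It follows that $f=\Theta\Phi-\Phi$, which gives \eqref{eq:Psi}.

The eigenvalues of $\Theta$ on $K$ are integers, and $(7a+2b)/2a$ is not an integer. So the operator in \eqref{eq:Psi} is injective on $K$ and bijective on quadratic forms. Hence $\Phi$ is a quadratic form.
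\end{proof}

\begin{lemma}\label{lem:round}
We have $\Phi=\kappa s^2/2$ for a constant $\kappa$.
\end{lemma}

\begin{proof}
We may assume that $r\ge2$. For $x,y\in N$ the identity $[x,y]_2$ says that the tensor
\[
T_{\mu\nu\rho}=\Psi_\mu\delta_{\nu\rho}-a\xi_\mu\Phi_{\nu\rho}+\sum_\sigma\Phi_{\mu\sigma}\Phi_{\sigma\nu\rho}
\]
is symmetric. As a polynomial in $\xi$, the function $\Phi$ has components of degrees $4$, $5$, $6$. The quartic component is a quadratic form in the $s_j$.

Restrict the quartic component to the plane of any two coordinates, say $\xi_1,\xi_2$, and write it as $(m_1\xi_1^4+2m\xi_1^2\xi_2^2+m_2\xi_2^4)/8$. It is even in each coordinate. So on this plane only $\sigma=1,2$ contribute to the cubic part of $T_{122}-T_{212}$. The coefficients of $\xi_1^3$ and $\xi_1\xi_2^2$ give
\begin{align*}
2a^2-am-m^2+(3m+a-2b)m_1&=0,\\
2a^2+(3a-2b)m-m^2+3(m-a)m_2&=0.
\end{align*}
By symmetry the first equation also holds with $m_2$ in place of $m_1$. Subtracting it from the second gives $(2b-4a)(m_2-m)=0$. So $m_2=m$, and likewise $m_1=m$. Thus the quartic component is $\kappa s^2/2$, where
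\begin{equation}\label{eq:kappa}
\kappa^2-b\kappa+a^2=0.
\end{equation}

Suppose that $\Phi$ has another nonzero component. Let $H$ be the lowest one, of degree $\theta\in\{5,6\}$. Then there is a block of type II, so $A^3=1$ and $\kappa\in\{12,300\}$. The part of degree $\theta$ of $\sum_\rho\xi_\rho(T_{\mu\nu\rho}-T_{\nu\mu\rho})$ is
\[
\big(3a\theta-8a-2b-\kappa(\theta-1)(\theta-4)\big)(\xi_\nu H_\mu-\xi_\mu H_\nu).
\]
The first factor is $-204-4\kappa$ or $-24-10\kappa$, so it is nonzero. Hence $H$ is a function of $s$. Being quadratic in $q$, it is a multiple of $s^2$, which contradicts $\theta>4$.
\end{proof}

\begin{lemma}\label{lem:kappa}
We have $\kappa=12$ if $A^3=1$, and $\kappa=4$ if $A^3=2$. In particular, \eqref{eq:kappa} holds for every $r\ge1$.
\end{lemma}

\begin{proof}
Consider the block of the first blowup over a point $P\in\Sing X$. By Lemma~\ref{lem:round} and by $[A,x]_1$ summed over $i$,
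\begin{equation}\label{eq:calibrate}
\gw{E,\nabla q_1}_1=\kappa s(q_1+\Theta q_1),\qquad \gw{cE_j}_1=a\,\partial_js.
\end{equation}
The second identity expresses the functions $\gw{e_k}_1$ of the block through $n$. Substitute them in the first identity, and set the variables of all other blocks to zero.

Let $n_0/A^3$ be the coefficient of $q_1^2$ in $n$. We compute $n_0$ with the original complex structure. Let $\Gamma\subset X$ be the image of a stable map in the corresponding class $\beta$. The inverse image of an ideal sheaf, when invertible, is $\pi$-nef. Applying this to $\mm_P$ shows that $\Gamma$ is singular at $P$. So $n_0=0$ if $A^3=2$. If $A^3=1$, then $\Gamma$ is the fiber through $P$, and it has a node or a cusp there.

\emph{Type} I. If $A^3=1$, the proper transform of $\Gamma$ under the first blowup is a smooth rational curve and the complete intersection of two members of $|A-E_1|$. So it lies in the smooth locus, has class $\beta$, and has normal bundle $\OOO(-1)^{\oplus2}$. Hence $n_0=1$. In both degrees, \eqref{eq:calibrate} gives $\gw{e_1}_1=as/2-2n/q_1$ and
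\[
3\kappa sq_1=A^3\cdot(q_1\gw{e_1}_1-4n).
\]
Therefore $\kappa=A^3\cdot(2n_0+a/6)$, as claimed.

\emph{Type} II. The form $u$ defines a tangent line of $\Gamma$ at $P$. So the ideal $(u,\mm_P^2)$ has total order $3$ on the normalization of $\Gamma$. By \eqref{eq:ideals} this order is at least $(2E_1+E_2)\cdot\beta=4$. Hence there are no such stable maps, and $n=\alpha q_1q_2+\alpha'q_2^2$. Now \eqref{eq:calibrate} gives
\[
\gw{e_1}_1=(\zeta-2)\frac{\partial n}{\partial q_1}-\frac{\partial n}{\partial q_2}-20q_1-10q_2
\]
and
\[
3(q_2-2q_1)\frac{\partial n}{\partial q_1}-(q_1+2q_2)\frac{\partial n}{\partial q_2}-20q_1^2-10q_1q_2=-\frac\kappa4(q_1+q_2)(7q_1-q_2).
\]
The only solution is $\alpha=1$, $\alpha'=0$, $\kappa=12$.
\end{proof}

Combining these lemmas with \eqref{eq:Pi}, we obtain
\begin{equation}\label{eq:final}
\begin{gathered}
B_{\mu\nu}=\kappa(s\delta_{\mu\nu}+\xi_\mu\xi_\nu),\qquad \Psi=(a\kappa/2-\kappa^2)s^2,\\
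\Pi_{\mu\nu}-aB_{\mu\nu}=-\kappa^2(s\delta_{\mu\nu}+\xi_\mu\xi_\nu).
\end{gathered}
\end{equation}

\section{A multiple eigenvalue}\label{sec:eigen}

\begin{theorem}\label{thm:eigen}
In Setup~\textup{\ref{setup}}, the operator $U$ on the big quantum cohomology of $W$ has an eigenvalue of multiplicity at least $r+2\ge3$.
\end{theorem}

Let $\Lambda\supset K$ be the fraction field of the completion of $\CC[q^{\pm1}]$ with respect to an ample class. The small quantum product is defined over $\Lambda[[Q]]$. Let $\KK$ be the field of Puiseux series in $Q$ over $\overline\Lambda$. The derivations $D$ and $\partial_i$ extend to $\KK$. The word \emph{order}, and the symbols $O$ and $o$, refer to powers of $Q$.

Let $\AAA$ be the direct factor of the quantum algebra over $\Lambda[[Q]]$ on which $U$ is nilpotent modulo $Q$. At $Q=0$ the operator $U$ preserves $M\oplus Kp$, is nilpotent on the quotient, kills $p$, and induces $-c$ on $M$. Hence the images of $1,A,l,p$ and of a basis of $N$ form a basis of $\AAA$. Modulo $Q$, the image of $M$ consists of multiples of $p$, and the classes $A$ and $E_i$ are nilpotent. So $\AAA$ is local, and its maximal ideal $I$ is spanned by $Q,A,l,p,N$. Moreover,
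\begin{equation}\label{eq:M}
M\subset\Lambda p+QI\quad\text{in }\AAA.
\end{equation}
Indeed, for $m\in M$ we have $E*m\in QI$, because $m\in\Lambda p+Q\AAA$, $E\in I$ and $E*p=O(Q^2)$. On the other hand, $E*m\equiv cm+(E,m)p$ modulo $QI$ by \eqref{eq:Ex}.

Let $\BBB$ be the direct factor of $\AAA\otimes\KK$ on which the eigenvalues of $A*{}$ are $o(Q^{1/2})$.

\begin{lemma}\label{lem:block}
The images of $1,A,E_1,\dots,E_r$ form a basis of $\BBB$.
\end{lemma}

\begin{proof}
Consider the $\Lambda[[Q^{1/4}]]$-lattice spanned by
\[
1,\quad Q^{-1/2}A,\quad Q^{-1}l,\quad Q^{-3/2}p,\quad Q^{-3/4}N.
\]
By \eqref{eq:AA}--\eqref{eq:Ax} and \eqref{eq:M}, the operator $Q^{-1/2}A*{}$ preserves it. Modulo $Q^{1/4}$ this operator kills $Q^{-3/4}N$. On the other four vectors, with the powers of $Q$ omitted, it acts by
\[
1\mapsto A,\qquad A\mapsto l+a,\qquad l\mapsto p+bA,\qquad p\mapsto al+a^2.
\]
This is a cyclic module generated by $1$, with characteristic polynomial $y^2(y^2-2a-b)$. By \eqref{eq:M}, the vectors $Q^{-3/4}E_i$ reduce to a basis of $Q^{-3/4}N$. Hensel's lemma gives the claim.
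\end{proof}

Let $\chi\colon\BBB\to\KK$ be an algebra homomorphism, and let $\lambda=\chi(2A-E)$ be the corresponding eigenvalue of $U$. Applying \eqref{eq:trace} to the local factor of $\chi$ gives
\begin{equation}\label{eq:char}
\chi(A)=D\lambda,\qquad\chi(E_i)=\partial_i\lambda.
\end{equation}
In particular, the coefficient $h$ of $Q^d$ in $\lambda$ satisfies $\partial h=(2d-1)h$.

\begin{lemma}\label{lem:leading}
For every $\chi$ we have $\lambda=\kappa sQ+o(Q)$. Moreover,
\[
\chi(l)=-aQ+o(Q),\qquad\chi(\nabla\xi_\mu)=\lambda_\mu+O(Q^2).
\]
\end{lemma}

\begin{proof}
All values of $\chi$ on $I$ have positive order. So $\lambda$ has the same order $d>1/2$ as $\chi(A)$. Put $d'=\min(d,1)$. Equation \eqref{eq:AA} gives the formula for $\chi(l)$.

Let $d_N$ be the least order of $\chi$ on $N$. By \eqref{eq:Al} and \eqref{eq:M}, the values of $\chi$ on $p$ and on $M$ have order at least $1+\min(d',d_N)$. Since $L$ is spanned by $M$ and the $E_i$, we get $d_N\ge d'$ and
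\[
\chi(\nabla\xi_\mu)=\lambda_\mu+O(Q^{1+d'}).
\]
Suppose that $d<1$. The leading coefficient of $\lambda$ has degree $2d-1\ne0$ in $q$, so $\chi(A)\chi(\nabla\xi_\mu)$ has order $2d$ for some $\mu$. By \eqref{eq:Ax} this order is at least $1+d$, a contradiction.

Thus $\lambda=\ell Q+o(Q)$, where $\partial\ell=\ell$. Equation \eqref{eq:Al} gives
\[
\chi(p)=\big(a^2s-(a+b)\ell+a\Theta\ell\big)Q^2+o(Q^2).
\]
Put $\ell=\kappa s+h$. Apply $\chi$ to \eqref{eq:Ax} and \eqref{eq:Ex} with $x\in N$, and take the coefficients of $Q^2$. Using \eqref{eq:first}, \eqref{eq:kappa} and \eqref{eq:final}, we obtain
\[
hh_\mu=\xi_\mu(\kappa\Theta-\kappa-a)h,\qquad h_\mu h_\nu=\delta_{\mu\nu}\big((a+\kappa)\Theta-2a-b\big)h.
\]
Suppose that $h\ne0$. By the first equation $dh$ is proportional to $ds$. Since $\partial h=h$, we have $dh=(h/s)\,ds$. So $\Theta h=2h$ and $h=(\kappa-a)s$. Multiplying the second equation by $\xi_\mu\xi_\nu$ and summing gives $2h=(2\kappa-b)s$. Hence $b=2a$, which is false.
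\end{proof}

Let $\OOO\subset K$ be the valuation ring defined by the multiplicity along the linear subspace where all the $s_j$ vanish. The variables $q_i$ of type I have valuation $1$, and those of type II are units.

\begin{lemma}\label{lem:integral}
The characteristic polynomial of $U|_\BBB$ has coefficients in $\OOO[[Q^{1/2}]]$.
\end{lemma}

\begin{proof}
In each block of type I replace $E_1,e_1$ by $q_1^{-1/2}E_1$, $q_1^{1/2}e_1$, and extend the valuation. The matrix of the pairing does not change. By Lemmas~\ref{lem:positive}(ii) and~\ref{lem:laurent} and the divisor axiom, the coefficient of $Q^d$ in the matrix of $U$ has no poles for $d>0$.

For $d=0$ the only poles come from the operator $c$ on the blocks of type I. There its matrix is $\frac2{q_1}\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$, which a constant change of basis turns into $\operatorname{diag}(4/q_1,0)$. Consequently
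\[
\det(x-U)\prod_{i\text{ of type I}}q_i\ \in\ \OOO[[Q]][x].
\]
Modulo $Q$ this is $x^{r+4}$ times a polynomial whose constant term is a unit, by \eqref{eq:det}. By Hensel's lemma, the characteristic polynomial of $U|_\AAA$ has coefficients in $\OOO[[Q]]$.

Substitute $x=2Q^{1/2}y$ and make this polynomial monic. By the proof of Lemma~\ref{lem:block} and by \eqref{eq:char}, which holds for all characters of $\AAA$, its reduction is $y^{r+2}(y^2-2a-b)$. Apply Hensel's lemma again.
\end{proof}

\begin{lemma}\label{lem:single}
The operator $U|_\BBB$ has only one eigenvalue.
\end{lemma}

\begin{proof}
Suppose not. Choose $\chi_1,\chi_2$ so that
\[
\lambda_1-\lambda_2=hQ^d+o(Q^d),\qquad h\ne0,
\]
with $d$ as small as possible. Subtract from $U|_\BBB$ the mean of its eigenvalues and divide by $Q^d$. The resulting operator has eigenvalues of nonnegative order. By Lemma~\ref{lem:integral}, their constant terms are integral over $\OOO$. Hence $h$ is integral over $\OOO$.

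The difference $\varepsilon=\chi_1-\chi_2$ satisfies
\[
\varepsilon(1)=0,\qquad\varepsilon(x*y)=\chi_1(x)\varepsilon(y)+\chi_2(y)\varepsilon(x).
\]
Let $d_0$ be the least order of $\varepsilon$ on cohomology classes. By \eqref{eq:AA}, \eqref{eq:Al}, \eqref{eq:M} and Lemma~\ref{lem:leading}, its values on $l$, $p$ and $M$ are $O(Q^{d_0+1})$. So the least order is attained on $A$ or on some $E_i$, and $d_0=d$ by \eqref{eq:char}.

Apply $\varepsilon$ to \eqref{eq:Ax} with $x=\nabla\xi_\mu$. The coefficient of $Q^{d+1}$ gives
\[
\kappa sh_\mu+\kappa d\,\xi_\mu h=-ad\,\xi_\mu h+\kappa(sh_\mu+\xi_\mu\Theta h).
\]
Therefore
\[
\Theta h=(1+a/\kappa)\,d\cdot h,\qquad\partial h=(2d-1)h.
\]
If $A^3=2$, then $1+a/\kappa=4$ and $\Theta=2\partial$. These equations are then incompatible.

If $A^3=1$, then $1+a/\kappa=6$, and so
\[
\sum_js_j\frac{\partial h}{\partial s_j}=(3\partial-\Theta)h=-3h.
\]
All conjugates of $h$ over $K$ satisfy the same equation. So the norm of $h$ is homogeneous of negative degree in the $s_j$, and it does not lie in $\OOO$. This contradicts the integrality of $h$.
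\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:eigen}}]
The factor $\BBB$ lifts to a decomposition $\widehat\BBB\times\CCC$ of the big quantum algebra over $\KK[[\tau]]$. Let $\sigma_k$ be the trace of the $k$th power of the traceless part of $U|_{\widehat\BBB}$. By Lemma~\ref{lem:single} it vanishes at $\tau=0$. By \eqref{eq:trace}, we have $\partial_\gamma\sigma_k=0$ for $\gamma\in\CCC$ and for $\gamma=1$.

By Lemma~\ref{lem:block} and Nakayama's lemma, the whole algebra is spanned by $\CCC$, $1$, $A$ and the $E_i$. So each $\partial\sigma_k/\partial\tau_j$ is a $\KK[[\tau]]$-linear combination of $D\sigma_k$ and the $\partial_i\sigma_k$. If $\sigma_k\in(\tau)^m$ with $m\ge1$, it follows that $\sigma_k\in(\tau)^{m+1}$. Thus $\sigma_k=0$ for all $k\ge1$. So $U$ has a single eigenvalue on $\widehat\BBB$, which has rank $r+2$.
\end{proof}

\section{Rationality}\label{sec:rat}

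\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
The smooth case is \cite{Gr}. The singular case follows from Theorems~\ref{thm:eigen} and~\ref{thm:atoms}.
\end{proof}

\begin{proposition}\label{prop:conic}
Let $P$ be a singular point of a double Veronese cone $X$ that is not mild. Then $X$ has an equation of the form \eqref{eq:conic} with $P=(0,0,1,0,0)$. If $P$ is of type \type{cA}{n} with $n\ge4$, then $X$ is rational.
\end{proposition}

\begin{proof}
Write $X$ as $z^2=\sum_j x_3^{6-j}P_j(x_1,x_2,y)$, where $\deg P_j=j$ and $P_6$ contains $y^3$. We may assume that $P=(0,0,1,0,0)$. Since $P$ is singular, $P_0=P_1=0$ and
\[
P_2=g_2,\qquad P_3=f_1y+g_3,\qquad P_4=f_0y^2+f_2y+g_4,
\]
where $f_i$ and $g_i$ are forms of degree $i$ in $x_1,x_2$. As $P$ is not of type \type{cA}{1}, the quadratic form $g_2+f_1y+f_0y^2$ has rank at most $1$. We use substitutions $y\mapsto y+x_3\ell(x_1,x_2)$ with $\ell$ linear.

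If $f_0\ne0$, such a substitution makes $g_2=f_1=0$. Then $g_3=0$, since $P$ is not of type \type{cA}{2}.

If $f_0=0$, then $f_1=0$. Also $g_2=0$, for otherwise the term $y^3$ would make $P$ a \type{cA}{2} point. The cubic term at $P$ is then reducible and monic in $y$. After a substitution it is divisible by $y$, so $g_3=0$.

In both cases we get \eqref{eq:conic}. The discriminant $P_{10}=P_5^2-4P_4P_6$ is nonzero. Otherwise either the branch divisor would have a multiple component, or $P_4=P_5=0$ and $P$ would not be terminal.

If $P$ is a \type{cA}{} point, then $f_0\ne0$, and completing the square in $y$ makes $f_2=0$. The point is of type \type{cA}{3} unless $g_4=0$. So for $n\ge4$ the form $P_4$ is a square. Then the generic conic has a rational point at $x_3=\infty$, and $X$ is rational.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:criterion}}]
Standard models exist by \cite{Sa}. So (i) follows from Theorem~\ref{thm:main}, Proposition~\ref{prop:conic} and Theorem~\ref{thm:shokurov}.

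For (ii) we use the following fact from \cite{KP}, recalled in \cite[\S4]{P26}. If a del Pezzo threefold of degree $d$ has $\rk\Cl>1$, then its $\QQ$-factorialization is one of the following:
\begin{itemize}
\item a $\PP^1$-bundle over a del Pezzo surface;
\item a quadric bundle over $\PP^1$;
\item the blowup of a smooth point on a $\QQ$-factorialization of a del Pezzo threefold of degree $d+1$.
\end{itemize}
The first two are rational. So either $X$ is rational, or it is obtained by blowing up $d-1\ge1$ points on a del Pezzo threefold $V$ of degree $d$ with $\rk\Cl(V)=1$.

If $d\ge4$, then $V$ is rational \cite{P19}. If $d=3$, then $V$ is a cubic, which is rational exactly when it is singular \cite{CG}. Let $d=2$. If $V$ has at worst \type{cA}{1} points, it is not rational. This follows from \cite{Vo} in the smooth case, and from Theorems~\ref{thm:eigen} and~\ref{thm:atoms} in the singular case. (The nodal case is also in \cite{CKPZ}.) If $V$ has any other singular point, projection from it gives an equation $z^2=w^2f_2+wf_3+f_4$ in which $f_2$ is a square. So $V$ is rational.
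\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:types}}]
The first assertion follows from Proposition~\ref{prop:conic} and \cite[Theorem~7.1(ii)]{P26}. It remains to give the examples. In each of them the equation contains a general sextic form $g_6(x_1,x_2)$. By Bertini's theorem $X$ is smooth off the fiber $x_1=x_2=0$, and this fiber is singular only at $P=(0,0,1,0,0)$. So $P$ is the only singular point.

For the types \type{cA}{1}, \type{cA}{2}, \type{cD}{4} take
\[
z^2=y^3+x_1^jx_3^{6-j}+x_2^kx_3^{6-k}+g_6,\qquad(j,k)=(2,2),\ (2,4),\ (3,3).
\]
The point $P$ is mild, and its principal part is the Brieskorn singularity with exponents $(2,3,j,k)$. Its monodromy has no eigenvalue $1$, so its link is a rational homology sphere. Hence $X$ is $\QQ$-factorial, and Theorem~\ref{thm:main} applies.

For the other three types we use \eqref{eq:conic}. Let $\FF_2\to\PP(1,1,2)$ be the minimal resolution, with negative section $\sigma$ and fiber $f$. Let $\Gamma$ be the proper transform of the curve $P_{10}=0$. The generic conic corresponds to the quaternion algebra $(P_4,P_{10})$, which is unramified outside $\Gamma\cup\sigma$.

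For general $P_4,P_5,P_6$ the point $P$ is of type \type{cA}{3}, and $\Gamma\in|5\sigma+10f|$ is smooth. The algebra ramifies along $\Gamma$, because the graded ring of $\Gamma$ is normal and $P_4$ is not a square modulo $P_{10}$. Put $\Delta_0=\Gamma$.

Next take
\[
P_4=\ell^2y+g_4,\qquad P_5=2\ell y^2+f_3y+g_5,\qquad P_6=y^3+f_4y+g_6,
\]
with general binary forms $f_i,g_i$ and a linear form $\ell$. The cubic term at $P$ is $y(y+\ell)^2$. The point is of type \type{cD}{5} if $\ell\ne0$, and of type \type{cE}{6} if $\ell=0$. Now $P_{10}$ is cubic in $y$, with leading coefficient $h=4(\ell f_3-g_4)$. So $\Gamma\in|3\sigma+10f|$ meets $\sigma$ transversally at the four zeros of $h$, and it is smooth by Bertini's theorem. The residue of the algebra along $\sigma$ is $h$. By reciprocity \cite{AM} the algebra also ramifies along $\Gamma$. Put $\Delta_0=\Gamma+\sigma$.

In both cases $\Delta_0$ is nodal and $|2K_{\FF_2}+\Delta_0|\ne\varnothing$. Take a standard model over a blowup $S$ of $\FF_2$. Its discriminant $\Delta$ contains the proper transform of $\Delta_0$. Since $\Delta_0$ has multiplicities at most $2$, we get $|2K_S+\Delta|\ne\varnothing$. By Theorem~\ref{thm:shokurov}, $X$ is not rational.
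\end{proof}

\begin{example}\label{ex:D4}
The double Veronese cone $z^2=y^3+x_1^3x_3^3+x_2^5x_3$ belongs to one of the families with a torus action in \cite[\S6]{P26}. It has two singular points, both of type \type{cD}{4} with reducible cubic term. In the chart $x_3=1$, $x_2\ne0$, the substitution $(x_1,y,z)=(x_2^2x',x_2^2y',x_2^3z')$ turns its equation into
\[
x_2(z'^2-y'^3-x'^3)=1.
\]
So this chart is an open subset of $\mathbb A^3$. Its complement consists of two irreducible members of $|A|$. Thus $X$ is both rational and factorial.
\end{example}

\appendix
\section{Invariants of contracted curves}

We prove \eqref{eq:dataI} and \eqref{eq:dataII}. By Proposition~\ref{prop:J} it suffices to treat the elementary blowup of an ordinary point. An insertion of $e_k$ requires the curve to pass through a general point of $E_k$. The number of these insertions equals the anticanonical degree of the curve.

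\subsection{Type I}
Here $E_1=\PP^1\times\PP^1$ has normal bundle $\OOO(-1,-1)$, so $Y_{111}=2$. Two unobstructed rulings pass through a point, which gives $R_1=2/q_1$. The conics through two general points form a pencil. Its total space has relative dualizing sheaf $\OOO(-1,-1)\boxtimes\OOO(1)$. By Serre duality the obstruction bundle is $\OOO_{\PP^1}(-1)$. Hence $\Omega_{11}=-1/q_1^2$.

\subsection{Type II}
The blowup of $uv+x^3+y^3=0$ at the origin contains two planes, with three nodes on their common line. The elementary blowup is a small resolution of it. Thus $E_2=\PP^2$ has normal bundle $\OOO(-2)$, and $E_1$ is a plane blown up at three collinear points. We have
\[
(E_1^3,\ E_1^2E_2,\ E_1E_2^2,\ E_2^3)=(1,1,-2,4).
\]
Let $h$ be the class of a line in $E_2$, and let $f$ be the class of each of the three flopping curves. The effective classes are $kh+jf$ with $k,j\ge0$. Such a class has anticanonical degree $k$ and monomial $q_1^{k-j}q_2^{j-2k}$.

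The multiple cover formula adds $3(E_i\cdot f)(E_j\cdot f)(E_k\cdot f)\zeta/(1-\zeta)$ to the triple intersections. This gives $Y$.

The flop of the three curves exchanges the roles of $E_1$ and $E_2$. By \cite{LR} it preserves the invariants with $k>0$. So $R$ and $\Omega$ are symmetric under $1\leftrightarrow2$, which exchanges $j$ and $3k-j$. It remains to treat $j\le3k/2$.

\emph{The case $k=1$.} The curves of class $h$ through a general point of $E_2$ form a pencil. As above, the obstruction bundle is $\OOO_{\PP^1}(-1)$. The curves of class $h+f$ through this point are the three unions of a line and a flopping curve. The normal bundle of such a union restricts to $\OOO(1)\oplus\OOO(-1)$ and $\OOO\oplus\OOO(-1)$ on the components. The two nonnegative summands span its fiber at the node, so the union is unobstructed. Neither class meets a general point of $E_1$. Hence
\[
R_2=-q_1/q_2^2+3/q_2,
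\]
as claimed.

\emph{The case $k=2$.} The curves of class $2h$ lie in $E_2$. So they contribute only to $\Omega_{22}$, by the two-point invariant $\nu$ of the total space of $\OOO_{\PP^2}(-2)$. In the quantum cohomology of that space, with hyperplane class $H$ and Novikov variable $T$, we have
\[
H*H=H^2+2TH,\qquad H*H^2=2TH^2-4\nu T^2H.
\]
The relation $H*H*H=4T\,H*H$ of \cite[\S4.6]{Ri} gives $\nu=-1$, in agreement with \eqref{eq:dataII}.

The other coefficients follow from associativity. Define operators by \eqref{eq:ci}, using the values of $\Omega$ proposed in \eqref{eq:dataII}. They are self-adjoint and kill $\nabla q_1$ and $\nabla q_2$. So their commutator is a skew form on a two-dimensional space with basis $E_1,E_2$. Its value on this basis involves only $Y$ and $R$, and it vanishes because the true operators commute. Thus the proposed operators commute too.

Let $\Omega'$ be the difference between the true and the proposed $\Omega$. Comparing the identity $(c_2e_n,cE_k)=(ce_n,c_2E_k)$ for the two sets of operators gives
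\[
\sum_m\big(C_{km}\,\partial_2\Omega'_{mn}+2Y_{2km}\Omega'_{mn}\big)=0.
\]
If the first nonzero term of $\Omega'$ has class $2h+jf$, then
\[
0=\det\big((j-4)C_{km}+2Y_{2km}|_{\zeta=0}\big)=3j(j-4).
\]
We have just excluded $j=0$. So $\Omega'$ has no terms with $j\le3$, and by symmetry $\Omega'=0$.

\begin{thebibliography}{CCGK}

\bibitem[AM]{AM} M.~Artin and D.~Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. (3) \textbf{25} (1972), 75--95.

\bibitem[Cai]{Cai} J.~Cai, \emph{The quartic threefold is symplectically irrational}, preprint, 2026.

\bibitem[CKPZ]{CKPZ} L.~F. Cavenaghi, L.~Katzarkov, D.~Pomerleano, and Z.~Zhang, \emph{An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.

\bibitem[CPS]{CPS} I.~Cheltsov, V.~Przyjalkowski, and C.~Shramov, \emph{Which quartic double solids are rational?}, J. Algebraic Geom. \textbf{28} (2019), 201--243.

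\bibitem[CM]{CM} K.~Cieliebak and K.~Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. \textbf{5} (2007), 281--356.

\bibitem[CG]{CG} C.~H. Clemens and P.~A. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. (2) \textbf{95} (1972), 281--356.

\bibitem[CCGK]{CCGK} T.~Coates, A.~Corti, S.~Galkin, and A.~Kasprzyk, \emph{Quantum periods for $3$-dimensional Fano manifolds}, Geom. Topol. \textbf{20} (2016), 103--256.

\bibitem[Gr]{Gr} M.~M. Grinenko, \emph{Mori structures on a Fano threefold of index $2$ and degree $1$}, Proc. Steklov Inst. Math. \textbf{246} (2004), 103--128.

\bibitem[Hu]{Hu} X.~Hu, \emph{Big quantum cohomology of Fano complete intersections}, arXiv:1501.03683.

\bibitem[Ir]{Ir} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, and T.~Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

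\bibitem[KP]{KP} A.~Kuznetsov and Yu.~Prokhorov, \emph{On higher-dimensional del Pezzo varieties}, Izv. Math. \textbf{87} (2023), 488--561.

\bibitem[LR]{LR} A.-M. Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau $3$-folds}, Invent. Math. \textbf{145} (2001), 151--218.

\bibitem[LT]{LT} J.~Li and G.~Tian, \emph{Comparison of algebraic and symplectic Gromov--Witten invariants}, Asian J. Math. \textbf{3} (1999), 689--728.

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[P19]{P19} Yu.~Prokhorov, \emph{Rationality of Fano threefolds with terminal Gorenstein singularities, I}, arXiv:1907.05678.

\bibitem[P26]{P26} Yu.~Prokhorov, \emph{Double Veronese cones with singularities}, arXiv:2605.11932.

\bibitem[Ri]{Ri} A.~F. Ritter, \emph{Circle-actions, quantum cohomology, and the Fukaya category of Fano toric varieties}, arXiv:1406.7174.

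\bibitem[Sa]{Sa} V.~G. Sarkisov, \emph{On conic bundle structures}, Math. USSR Izv. \textbf{20} (1983), 355--390.

\bibitem[Sh]{Sh} V.~V. Shokurov, \emph{Prym varieties: theory and applications}, Math. USSR Izv. \textbf{23} (1984), 83--147.

\bibitem[Vo]{Vo} C.~Voisin, \emph{Sur la jacobienne interm\'ediaire du double solide d'indice deux}, Duke Math. J. \textbf{57} (1988), 629--646.

\end{thebibliography}
\end{document}
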